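\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{eg}[thm]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frkS}{\mathfrak{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ab}{{\alpha\beta}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\seteq}{\mathbin{:=}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Eu}{Eu}

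\title[S-duality of instanton partition function]
{S-duality of instanton partition function\\ with adjoint matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the S-duality conjecture for the Nekrasov partition function of the
four-dimensional $\calN=2^*$ $\mathrm{U}(N)$ gauge theory, for every $N$.
Under $\tau\mapsto-1/\tau$ this function transforms by the integral operator
whose kernel is the wave function of the hyperbolic Ruijsenaars system.
It follows that Pestun's partition function of the $\mathrm{SU}(N)$ theory on
the round or squashed four-sphere is modular for every real mass.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behavior of the instanton partition function
under inversion of the gauge coupling.
Theorem \ref{thm:main} in \S\ref{subsec:main} determines this behavior exactly
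for the gauge group $\mathrm{U}(N)$ with an adjoint hypermultiplet.
It is the form which the electric-magnetic duality of Montonen and Olive
\cite{MO} takes in instanton counting.

The AGT relation \cite{AGT,W} identifies instanton partition functions with
conformal blocks, and one of its aims was to explain S-duality by modular
invariance. The norm formula for logarithmic primaries, proposed in \cite{Z}
and proved in \cite{Y}, supplies the residues needed in the recursive proofs of
this relation. However, such proofs yield identities of power series in
$q=e^{2\pi\ii\tau}$, whereas S-duality compares expansions at two different
cusps. We will show that the same residues are the key to this comparison, in
every rank.

The partition function and its poles are recalled in \S\ref{subsec:nek} and
\S\ref{subsec:pole}, and the integral kernel in \S\ref{subsec:wave}.
The conjecture and the earlier work on it are described in \S\ref{subsec:conj}.

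\subsection{Instanton partition function}\label{subsec:nek}

Fix $N\ge2$. We use complex parameters $b,g$ and set
\[
\ep_1\seteq b,\quad \ep_2\seteq b^{-1},\quad Q\seteq\ep_1+\ep_2,\quad
g^*\seteq Q-g,\quad \gamma\seteq gg^*.
\]
The mass $m$ of the hypermultiplet is given by $g=Q/2+\ii m$.
The variables $a,x\in\bbC^N$ are always related by
\[ a=\ii x, \]
and a function of one is regarded as a function of the other.
We write $a_\ab\seteq a_\alpha-a_\beta$ and $a^2\seteq\sum_\alpha a_\alpha^2$.

Let $Y=(Y_1,\ldots,Y_N)$ be an $N$-tuple of partitions.
Denote by $Y_{\alpha,i}$ and $Y^\vee_{\alpha,j}$ the lengths of the $i$-th row
and the $j$-th column of $Y_\alpha$. For a box $\square=(i,j)$ put
\[
E_\ab(\square)\seteq a_\ab-(Y^\vee_{\beta,j}-i)\ep_1+(Y_{\alpha,i}-j+1)\ep_2 .
\]
The Nekrasov partition function \cite{N} with adjoint matter is
\begin{align}\label{eq:Z}
Z\seteq\sum_{k\ge0}q^kZ_k,\qquad Z_k\seteq\sum_{|Y|=k}z_Y,\qquad
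z_Y\seteq\prod_{\alpha,\beta=1}^N\prod_{\square\in Y_\alpha}
\Bigl(1+\frac{\gamma}{E_\ab(\square)(E_\ab(\square)-Q)}\Bigr).
\end{align}
For example,
$Z_1=(1-\gamma)\sum_\alpha\prod_{\beta\ne\alpha}
\bigl(1+\frac{\gamma}{a_\ab(a_\ab+Q)}\bigr)$.

Let $\Gamma_b$ be the double gamma function with periods $\ep_1,\ep_2$,
normalized by $\Gamma_b(Q/2)=1$. It has no zeros, and its poles are at
$-r\ep_1-s\ep_2$ ($r,s\in\bbZ_{\ge0}$).
For $\im\tau>0$ and $q=e^{2\pi\ii\tau}$, the full partition function is
\begin{align}\label{eq:F}
\begin{split}
&F_\tau(x)\seteq e^{\pi\ii\tau x^2}\,\Phi\,\hZ,\\
&\Phi\seteq\prod_{\alpha\ne\beta}\frac{\Gamma_b(g^*+a_\ab)}{\Gamma_b(Q+a_\ab)},
\qquad \hZ\seteq Z\prod_{n\ge1}(1-q^n)^{N(1-\gamma)}.
\end{split}
\end{align}
The three factors are the classical, one-loop and instanton contributions.
Under the AGT relation, $Z$ corresponds up to a power of $\prod(1-q^n)$ to the
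torus block of the algebra $\mathcal{W}(\mathfrak{sl}_N)$ with one
semi-degenerate field, of conformal weight $N(N-1)\gamma/2$ (see
\cite{W,FL2}). This interpretation is not used in our proof.

\subsection{Poles and norm of logarithmic primary}\label{subsec:pole}

For $N=2$ the function $Z$ has poles at $a_{12}=\pm(r\ep_1+s\ep_2)$,
$r,s\ge1$, the zeros of the Kac determinant.
The residue is a multiple of $Z$ at $a_{12}=-r\ep_1+s\ep_2$.
The multiplier is a product of fusion polynomials divided by the leading
coefficient $R_{r,s}$ of the norm of logarithmic primary \cite{Po,FL1,HJS,Y}.
The extension to all $N$ is due to Sysoeva and Bykov \cite{SB}.

In the normalization \eqref{eq:F} the multiplier disappears.
We will see that, for $b^2$ irrational and in the variable $a$, the residue
formula reads
\begin{align}\label{eq:exchange}
F_\tau(z+r\ep_1+s\ep_2,\,z,\,a_3,\ldots,a_N)
=F_\tau(z+s\ep_2,\,z+r\ep_1,\,a_3,\ldots,a_N).
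\end{align}
Note that this condition does not involve $\tau$.

\subsection{Ruijsenaars wave function}\label{subsec:wave}

Assume
\begin{align}\label{eq:domain}
\re b>0,\qquad 0<\re g<\re Q .
\end{align}
With the double sine function $S_b(z)\seteq\Gamma_b(z)/\Gamma_b(Q-z)$, put
\[
\mu(x)\seteq\frac1{N!}\prod_{\alpha\ne\beta}
\frac{S_b(g+\ii x_\ab)}{S_b(\ii x_\ab)},\qquad
K(u)\seteq S_b(\tfrac{g^*}2+\ii u)S_b(\tfrac{g^*}2-\ii u).
\]
For $x,p\in\bbR^N$, the wave function of Halln\"as and Ruijsenaars \cite{HR}
is defined by induction on the number of variables.
In one variable it is $e^{2\pi\ii px}$, and
\begin{align}\label{eq:Psi}
\Psi_p(x)\seteq S_b(g)^{N-1}\int_{\bbR^{N-1}}
e^{2\pi\ii p_N(\sum x_\alpha-\sum y_\beta)}
\prod_{\alpha,\beta}K(x_\alpha-y_\beta)\,\Psi_{p'}(y)\,\mu(y)\,dy .
\end{align}
Here $p'=(p_1,\ldots,p_{N-1})$, and $\mu(y)$ is the weight in $N-1$ variables.
We define
\begin{align}\label{eq:U}
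\begin{split}
&\psi(x,p)\seteq\Psi_p(x)\prod_{\alpha\ne\beta}S_b(g^*+\ii p_\ab),\\
&(Uf)(p)\seteq\int_{\bbR^N}\psi(-x,p)f(x)\mu(x)\,dx .
\end{split}
\end{align}
Up to normalization, $\psi$ is the ellipsoid partition function of the
three-dimensional theory $T[\mathrm{U}(N)]$ on the S-duality wall
\cite[\S3]{BKK}.

\subsection{S-duality conjecture}\label{subsec:conj}

Let $b>0$, $m\in\bbR$ and $\Upsilon(z)\seteq1/(\Gamma_b(z)\Gamma_b(Q-z))$.
Pestun \cite{Pe} (for $b=1$) and Hama and Hosomichi \cite{HH} expressed the
partition function of the $\calN=2^*$ $\mathrm{SU}(N)$ theory on the
four-sphere as a constant times
\begin{align}\label{eq:sphere}
\calZ(\tau)\seteq\int_{x\in\bbR^N,\ \sum x_\alpha=0}
e^{-2\pi x^2\im\tau}\prod_{\alpha\ne\beta}
\frac{\Upsilon(\ii x_\ab)}{\Upsilon(g+\ii x_\ab)}\;|Z|^2\,dx .
\end{align}
S-duality predicts that $\calZ$ is modular. More precisely, it predicts that
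the partition function of the wall is the kernel which carries $F_\tau$ to
$F_{-1/\tau}$:
\begin{align}\label{eq:conj}
UF_\tau\stackrel{?}{=}(\text{automorphy factor})\cdot F_{-1/\tau}.
\end{align}
This proposal comes from \cite{DGG,HLP}. Both statements are formulated for
general $N$ and $m$ in \cite[Appendix B]{BFHR}.

For $N=2$, \eqref{eq:conj} is Teschner's formula \cite{T} for the Virasoro
torus block. Nemkov \cite{Ne} checked that this formula is compatible with the
residues of \S\ref{subsec:pole}. For central charge $c>25$, probabilistic
Liouville theory gives the bootstrap formula on the torus \cite{GKRV} and a
unitary action of the mapping class group on blocks \cite{BGKRX}.
See also \cite[Remark 11.5]{GRW} for a probabilistic derivation of the kernel.

For general $N$, S-duality has been studied through the formal expansion at
large $a$, where it becomes the modular anomaly equation \cite{MNW,BFFLM}.
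As far as we know, neither \eqref{eq:conj} nor the modularity of
\eqref{eq:sphere} has been proved for any $N\ge3$, apart from the special masses
at which $Z$ is independent of $a$.

\subsection{Main result of this paper}\label{subsec:main}

Put
\[ d\seteq\frac N2+\frac{N(N-1)}2\,\gamma . \]

\begin{thm}\label{thm:main}
Let $N\ge2$, let $(b,g)$ satisfy \eqref{eq:domain}, and let $\im\tau>0$.
Then the series $Z$ converges for all $x\in\bbR^N$, and for all $p\in\bbR^N$
\begin{align}\label{eq:main}
\int_{\bbR^N}\psi(-x,p)\,F_\tau(x)\,\mu(x)\,dx
=(-\ii\tau)^{-d}\,F_{-1/\tau}(p).
\end{align}
The integral converges absolutely, and the power is the principal one.
\end{thm}

Since $F_{\tau+1}=e^{\pi\ii x^2}F_\tau$, this determines the action of the whole
modular group.

\begin{cor}\label{cor:sphere}
For all $N\ge2$, $b>0$ and $m\in\bbR$, the function
\[
(\im\tau)^{d-1/2}\,\Bigl|\prod_{n\ge1}(1-q^n)\Bigr|^{2N(1-\gamma)}\calZ(\tau),
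\qquad\gamma=\frac{Q^2}4+m^2,
\]
is invariant under $\mathrm{SL}_2(\bbZ)$.
In particular $\partial_m^{\,j}\log\calZ$ is $\mathrm{SL}_2(\bbZ)$-invariant
for every $j\ge3$.
\end{cor}

The results which we quote are stated as Facts, mostly in \S\ref{sec:pre}.
The proofs of the theorem and the corollary occupy \S\ref{sec:proof}, which
opens with an outline. In \S\ref{sec:rmk} we discuss other gauge theories.

\section{Preliminaries on Ruijsenaars system and instanton counting}\label{sec:pre}

Below, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Double gamma function}

For $\ep\in\{\ep_1,\ep_2\}$ we have
\begin{align}\label{eq:shift}
\begin{split}
&\frac{\Gamma_b(z+\ep)}{\Gamma_b(z)}=\frac{\sqrt{2\pi}\,\ep^{\ep z-1/2}}{\Gamma(\ep z)},
\qquad \frac{S_b(z+\ep)}{S_b(z)}=2\sin\pi\ep z,\\
&S_b(z)^{-1}S_b(-z)^{-1}=-4\sin(\pi\ep_1z)\sin(\pi\ep_2z).
\end{split}
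\end{align}
The Stirling expansion of $\Gamma_b$ has the following standard consequences.

\begin{fct}[\cite{Ba,R}]\label{fct:stirling}
The following estimates are locally uniform in $b$ ($\re b>0$) and $g,u\in\bbC$.

(1) For large real $|v|$, the ratio of $|S_b(u+\ii v)|$ to
$e^{\pi\re(u-Q/2)|v|}$ is bounded above and below by positive constants.

(2) As $z\to\infty$ in a half plane $\re z\ge-C$,
\[
\omega(z)\seteq\frac{\Gamma_b(g+z)\Gamma_b(g^*+z)}{\Gamma_b(z)\Gamma_b(Q+z)}
=z^\gamma\bigl(1+O(z^{-1})\bigr).
\]
\end{fct}

Set $\bfc(a)\seteq\prod_{\alpha<\beta}S_b(a_\ab)/S_b(g+a_\ab)$ and
$\Omega(a)\seteq\prod_{\alpha<\beta}\omega(a_\ab)$. The definitions give
\begin{align}\label{eq:cOmega}
\begin{split}
&N!\,\mu=\frac1{\bfc(a)\bfc(-a)},\qquad \Phi=\bfc(a)\Omega(a),\\
&N!\,\mu\Phi^2=\Omega(a)\Omega(-a)
=\prod_{\alpha\ne\beta}\frac{\Upsilon(a_\ab)}{\Upsilon(g+a_\ab)}.
\end{split}
\end{align}

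\subsection{Macdonald operators and spectral transform}

For $I\subset\{1,\ldots,N\}$ let $\one_I$ be its indicator vector.
The Macdonald operators $D_1,\ldots,D_N$ act in the variable $a$ by
\begin{align}\label{eq:D}
\begin{split}
&(D_lf)(a)\seteq\sum_{|I|=l}A_I(a)f(a+\ep_1\one_I),\\
&A_I(a)\seteq\prod_{\alpha\in I,\ \beta\notin I}
\frac{\sin\pi\ep_1(a_\ab+g)}{\sin\pi\ep_1a_\ab}
=\frac{\bfc(a)}{\bfc(a+\ep_1\one_I)}\quad
\text{(the last form for }I=\{1,\ldots,l\}).
\end{split}
\end{align}
Put $e_l(p)\seteq\sum_{|I|=l}e^{2\pi\ep_1\one_I\cdot p}$.

\begin{fct}[\cite{HR,B2,B3,B4,BK}]\label{fct:psi}
Assume \eqref{eq:domain}.

(1) $\psi(x,p)$ is symmetric in $x$, and $\psi(x,p)=\psi(p,x)=\psi(-x,-p)$.

(2) For fixed real $p$, $\psi(x,p)$ is holomorphic in the strip
$|\im x_\alpha|<\re g^*/2$, with at most exponential growth on smaller closed
strips. Translation of $x$ by $(u,\ldots,u)$ multiplies it by
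$e^{2\pi\ii u\sum p_\alpha}$, which extends it to the translates of this strip.

(3) If $0<b\le1$ and $\re g<\ep_2$, then
$D_l\psi(\cdot,p)=e_l(p)\psi(\cdot,p)$.

(4) If $b$ and $g$ are real, then $U$ extends to a unitary operator on the space
of symmetric functions in $L^2(\bbR^N,\mu)$.
\end{fct}

These statements are collected in \cite{BK} in terms of $\Psi$ and $S_2=1/S_b$.
The identity $\psi(x,p)=\psi(p,x)$ is the combination of the bispectral duality
\cite[Theorem 5]{B2} and the reflection symmetry \cite[Theorem 5]{B4}.
In \cite{B3,BK} the transform with kernel $\Psi$ is unitary onto the space with
weight $\mu|_{g\to g^*}$. This weight is
$\mu(p)\prod_{\alpha\ne\beta}S_b(g^*+\ii p_\ab)^2$, which gives (4).

We need the bound of \cite[Proposition 1]{BK} with only a polynomial loss.

\begin{lem}\label{lem:psibound}
Locally uniformly on \eqref{eq:domain}, for $x,p\in\bbR^N$ we have
\[
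|\psi(x,p)|\le Ce^{C|x|}(1+|p|)^C
\exp\Bigl(-\pi\re g\sum_{\alpha<\beta}|p_\ab|\Bigr).
\]
\end{lem}

\begin{proof}
By Facts \ref{fct:psi} (1) and \ref{fct:stirling} (1), it suffices to show
$|\Psi_p(x)|\le C(1+|x|)^Ce^{-\pi\re g\sum_{\alpha<\beta}|x_\ab|}$.
By induction, the integrand of \eqref{eq:Psi} is at most
\[
C(1+|y|)^Ce^{-\pi\re g(L+\sum_{\alpha<\beta}|x_\ab|)},\qquad
L\seteq\sum_{\alpha,\beta}|x_\alpha-y_\beta|
-\sum_{\alpha<\beta}|x_\ab|-\sum_{\alpha<\beta}|y_\ab| .
\]
If $n(u)\seteq\#\{\alpha\mid x_\alpha<u\}-\#\{\beta\mid y_\beta<u\}$, then
$L=\int_\bbR n(u)(n(u)-1)\,du$.
Hence $L$ is at least twice the sum of the distances from the $y_\beta$ to the
interval $[\min x_\alpha,\max x_\alpha]$. Integration in $y$ gives the bound.
\end{proof}

Our proof expands around $g=\ep_1$, where everything is explicit. Put
\[
V(x)\seteq\prod_{\alpha<\beta}x_\ab,\qquad
\Delta(x)\seteq\prod_{\alpha<\beta}2\sinh\pi\ep_1x_\ab,\qquad
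\widehat f(p)\seteq\int_{\bbR^N}e^{-2\pi\ii x\cdot p}f(x)\,dx.
\]

\begin{lem}\label{lem:free}
Let $b>0$ and $g=\ep_1$. Then $N!\mu=\Delta^2$, $\Delta\Phi=V$ and $\hZ=1$.
For symmetric $f$, the function $\Delta\,Uf$ is a fixed non-zero multiple of
$\widehat{\Delta f}$. The formula \eqref{eq:main} holds for
$\tau\in\ii\bbR_{>0}$.
\end{lem}

\begin{proof}
The first two identities follow from \eqref{eq:shift}.
We have $\gamma=1$, and a removable corner of $Y_\alpha$ has
$E_{\alpha\alpha}=\ep_2$. So $z_Y=0$ unless $Y$ is empty.

Next, $K(u)=1/(2\cosh\pi\ep_1u)$. Put $\theta(u)\seteq(1+e^{2\pi\ep_1u})^{-1}$.
The Cauchy determinant $\det K(x_\alpha-y_\beta)$ of size $N$ gives, in the limit
$y_N\to\infty$,
\[
\Delta(x)\Delta(y)\prod_{\alpha\le N,\ \beta<N}K(x_\alpha-y_\beta)
=\pm\det\bigl(\theta(x_\alpha-y_\beta)-\theta(x_N-y_\beta)\bigr)_{\alpha,\beta<N}.
\]
The integral of $(\theta(x_\alpha-y)-\theta(x_N-y))e^{2\pi\ii vy}$ over
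$y\in\bbR$ is a constant times
$(e^{2\pi\ii vx_\alpha}-e^{2\pi\ii vx_N})/\sinh\pi\ep_2v$.
By induction, \eqref{eq:Psi} therefore shows that
$\Psi_p(x)\Delta(x)\prod_{\alpha<\beta}\sinh\pi\ep_2p_\ab$ is a non-zero
constant times $\det(e^{2\pi\ii x_\alpha p_\beta})$.
Since $S_b(\ep_2+\ii v)S_b(\ep_2-\ii v)=\sinh(\pi\ep_2v)/\sinh(\pi\ep_1v)$,
the same is true of $\Delta(x)\Delta(p)\psi(x,p)$.
This proves the statement on $U$.

As $V$ is a homogeneous harmonic polynomial, we get
$UF_{\ii t}=C_0t^{-N^2/2}F_{\ii/t}$ with $C_0$ independent of $t>0$.
Unitarity at $t=1$ gives $|C_0|=1$. Evaluation at $p=0$, where the integrand is
non-negative, gives $C_0>0$. Finally $d=N^2/2$.
\end{proof}

\subsection{Characters of tangent spaces}\label{subsec:char}

Here $\ep_1,\ep_2$ may be independent variables.
A character is a finite sum $\chi=\sum n_we^w$, where $n_w\in\bbZ$ and the weights
$w$ are linear forms in $(a,\ep_1,\ep_2)$.
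We write $\chi^*\seteq\sum n_we^{-w}$, and $f[\chi]\seteq\prod f(w)^{n_w}$ for a
function $f$. Put $q_1\seteq e^{\ep_1}$, $q_2\seteq e^{\ep_2}$,
$P\seteq(1-q_1)(1-q_2)$, and
\[
T_Y\seteq\sum_{\alpha,\beta}\sum_{\square\in Y_\alpha}
\bigl(e^{E_\ab(\square)}+e^{Q-E_\ab(\square)}\bigr),\qquad
\chi_Y\seteq\sum_\alpha e^{a_\alpha}
\Bigl(1-P\sum_{(i,j)\in Y_\alpha}q_1^{i-1}q_2^{j-1}\Bigr).
\]
Then $z_Y=\prod_w(1-g/w)$, where $w$ runs over the $2N|Y|$ weights of $T_Y$.

\begin{fct}\label{fct:inst}
(1) \cite{NY} $P^*T_Y=\chi_\emptyset\chi_\emptyset^*-\chi_Y\chi_Y^*$.

(2) \cite{NY} The rational function $Z_k$ has no pole along a hyperplane
$r\ep_1=s\ep_2$ with $r,s\in\bbZ_{\ge1}$.

(3) \cite{CO} For $N=1$ and $\ep_1\ep_2=1$ we have
$Z=\prod_{n\ge1}(1-q^n)^{\gamma-1}$.
\end{fct}

Statement (1) is the ADHM description of the tangent space to the framed moduli
space at the fixed point $Y$. For (2), recall that $Z_k$ is an equivariant
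integral over this space. A one-parameter subgroup with $\ep_1,\ep_2>0$ and $a=0$
contracts the Uhlenbeck space to its origin, so its fixed locus in the moduli
space is compact. Localization to this locus shows that $Z_k$ is regular at the
corresponding point.

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

By analytic continuation it will be enough to treat the following parameters,
which we assume in Steps 1--3:
\begin{align}\label{eq:param}
0<b<1,\quad b^2\text{ a quadratic irrational},\quad
\tau=\ii t\ (t>0),\quad g=\ep_1+h,\ |h|\le h_0 .
\end{align}
Here $0<2h_0<\min(\ep_1,\ep_2-\ep_1)$, so that $\re g^*>\ep_1+h_0$.
We write $f^{(j)}$ for the coefficient of $h^j$ in $f$.
Constants may depend on $N,b,t$ and $j$.

The argument runs as follows.
\begin{description}
\item[Step 1]
By \eqref{eq:exchange}, any product of Macdonald operators can be applied to
$F_{\ii t}$ without creating poles near $\bbR^N$.
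The transform $U$ turns these products into multiplication operators.
\item[Step 2]
We estimate these products. It follows that every Taylor coefficient in $h$ of
$\Delta\,UF_{\ii t}$ is bounded by a polynomial times $e^{-\pi p^2/t}$.
\item[Step 3]
We show that the two sides of \eqref{eq:main} have asymptotically equal norms
after multiplication by large exponential weights.
\item[Step 4]
Consider the first non-zero Taylor coefficient of the difference of the two
sides. By Step 2 and Hardy's uncertainty principle, it is a polynomial times a
Gaussian, divided by $\Delta$. Step 3 forces the polynomial to vanish.
\end{description}
The auxiliary lemmas are proved in \S\ref{subsec:lemmas}, independently of these
steps.

\subsection{Step 1. Cancellation of poles}

For $s\in\bbZ$ let $\sigma_s$ be the reflection
\[ \sigma_s(a)\seteq(a_2+s\ep_2,\,a_1-s\ep_2,\,a_3,\ldots,a_N), \]
whose mirror is $a_{12}=s\ep_2$. Let $\calM$ be the space of meromorphic
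functions $f$ of $(a,g)\in\bbC^{N+1}$ which are symmetric in $a$ and satisfy the
following conditions.
\begin{description}
\item[(i)] $f/\prod_{\alpha\ne\beta}\Gamma_b(g^*+a_\ab)$ is entire.
\item[(ii)] For all $r,s\in\bbZ$, $f=f\circ\sigma_s$ on the hyperplane
$a_{12}=r\ep_1+s\ep_2$.
\end{description}
Condition (ii) is \eqref{eq:exchange}. It is a two-period version of the
quasi-invariance used by Chalykh \cite{Ch}, and the stability under $D_l$ below
is modeled on that setting.

\begin{lem}\label{lem:M}
We have $F_\tau\in\calM$, and $\calM$ is stable under $D_1,\ldots,D_N$ and
$D_N^{-1}$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:res} (1) and \ref{lem:conv}, the poles of $Z$ are cancelled by
the zeros of $\prod\Gamma_b(Q+a_\ab)^{-1}$. This gives (i) for $F_\tau$.
On the hyperplane in (ii) we have $a^2-(\sigma_sa)^2=2rs$.
So for $r,s\ge1$, condition (ii) follows from Lemma \ref{lem:res} (2).
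The condition for $(r,s)$ is equivalent to that for $(-r,s)$ by applying
$\sigma_s$, and to that for $(-r,-s)$ by exchanging $a_1$ and $a_2$.
It is trivial if $r=0$, and follows from symmetry if $s=0$.

The operator $D_N$ is the translation by $(\ep_1,\ldots,\ep_1)$, so
$D_N^{\pm1}$ preserve $\calM$. Now let $f\in\calM$ and consider $D_lf$.
By \eqref{eq:shift}, the quotient
$f(a+\ep_1\one_I)/\prod\Gamma_b(g^*+a_\ab)$ is an entire function times
$\prod_{\alpha\in I,\beta\notin I}\Gamma(1-\ep_1(g+a_\ab))$.
The poles of this product are cancelled by the numerator of $A_I$.
Thus (i) for $D_lf$ can fail only through simple poles along the mirrors of the
$\sigma_s$ and their images under permutations.

The coefficients $A_I$ are $\ep_2$-periodic in each $a_\alpha$, so $D_l$ commutes
with $\sigma_s$. Put $f_\pm\seteq f\pm f\circ\sigma_s$.
Then $D_lf_+$ is $\sigma_s$-invariant, and hence cannot have a simple pole along
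the mirror. By (ii), every $f_-(a+\ep_1\one_I)$ vanishes on the mirror, so
$D_lf_-$ has no pole there either. This proves (i), and also (ii) for $r=0$.
If $r\ne0$, the $A_I$ are generically regular on $a_{12}=r\ep_1+s\ep_2$ because
$b^2$ is irrational. All the $f_-(a+\ep_1\one_I)$ vanish there.
Hence $D_lf-(D_lf)\circ\sigma_s=D_lf_-$ vanishes there.
\end{proof}

Call $\lambda\in\bbZ^N$ dominant if $\lambda_1\ge\cdots\ge\lambda_N$.
For such $\lambda$ put $m_l\seteq\lambda_l-\lambda_{l+1}$ with
$\lambda_{N+1}=0$, and
\[
D_\lambda\seteq D_1^{m_1}\cdots D_N^{m_N},\qquad
e_\lambda(p)\seteq\prod_le_l(p)^{m_l}
=\sum_{\nu\in\bbZ^N}M_{\lambda\nu}e^{2\pi\ep_1\nu\cdot p}.
\]
The $M_{\lambda\nu}$ are non-negative integers. They equal $1$ on the orbit
$\frkS_N\lambda$ and vanish outside its convex hull.

\begin{prp}\label{prp:inter}
Fix a dominant $\lambda$. Then $D_\lambda F_{\ii t}$ is holomorphic in $(x,h)$
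for $|\im x_\ab|<\ep_1+h_0$. If $|\im x_\ab|\le\ep_1$ and $\im x$ is bounded, it
is $O(e^{-\pi t|x|^2/2})$ uniformly in $h$. Moreover
\begin{align}\label{eq:inter}
UD_\lambda F_{\ii t}=e_\lambda\cdot UF_{\ii t}.
\end{align}
In particular $UF_{\ii t}$ decays faster than any exponential, uniformly in $h$.
\end{prp}

\begin{proof}
Holomorphy follows from Lemma \ref{lem:M} and (i).
The function $D_\lambda F_{\ii t}$ is a finite sum of shifts of $F_{\ii t}$ with
trigonometric coefficients. Let $\im x$ be bounded.
By Lemma \ref{lem:conv}, Fact \ref{fct:stirling} and \eqref{eq:cOmega}, each term
is $O(e^{-\pi t|x|^2+C|x|})$ after multiplication by a fixed number of factors
$x_\ab-\text{const}$. Lemma \ref{lem:divide}, applied to the sum, removes these
factors.

For \eqref{eq:inter} it suffices to show $UD_lf=e_l\,Uf$ for symmetric $f$ with
the holomorphy and decay just proved.
The factor of $\mu A_I$ belonging to a pair $\alpha\in I$, $\beta\notin I$ is
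$\rho(a_\ab)$, where
\[ \rho(z)\seteq-2\sin(\pi\ep_2z)\,S_b(g+\ep_1+z)\,S_b(g-z). \]
This function is holomorphic for $-\ep_1\le\re z\le0$, and
$\rho(z-\ep_1)=\rho(-z)$.
By Fact \ref{fct:psi} (2) we may move the contour from $\bbR^N$ to
$\bbR^N+\ii\ep_1\one_I$. In the variable $x$ this gives
\[
\int(\mu A_I)(x)f(x-\ii\ep_1\one_I)\psi(-x,p)\,dx
=\int(\mu A_I)(-x)f(x)\psi(-x-\ii\ep_1\one_I,p)\,dx .
\]
Sum over $I$, and use Fact \ref{fct:psi} (3) and $\mu(-x)=\mu(x)$.
For the last statement take $\lambda=(n,0,\ldots,0)$ and $(0,\ldots,0,-n)$, and
use Lemma \ref{lem:psibound}.
\end{proof}

\subsection{Step 2. Gaussian estimate}

Macdonald operators were used to bound spectral transforms in \cite{BK}.
Here we let their order tend to infinity. Put
\[
\kappa\seteq\pi t\ep_1^2,\qquad
\delta(x)\seteq\min\bigl(1,\min_{\alpha\ne\beta}|\re x_\ab|\bigr).
\]

\begin{lem}\label{lem:DF}
For each $j$ there is $C$ such that, for all dominant $\lambda$ and
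$x\in\bbR^N$,
\[
|(\Delta D_\lambda F_{\ii t})^{(j)}(x)|
\le C(1+|\lambda|+|x|)^Ce^{\kappa\lambda^2-\pi tx^2}.
\]
\end{lem}

\begin{proof}
The coefficients of the operator $\Delta D_l\Delta^{-1}$ are
\[
\prod_{\alpha\in I,\ \beta\notin I}
\bigl(\cos(\pi\ep_1h)+\sin(\pi\ep_1h)\cot\pi\ep_1(a_\ab+\ep_1)\bigr).
\]
Each cotangent is bounded by $C/\delta$, and $\delta$ is unchanged by real shifts
of $a$. Put $G\seteq\Delta\Phi\hZ$. For $x\in\bbC^N$ with $\delta(x)>0$ we obtain
\begin{align}\label{eq:expand}
(\Delta D_\lambda F_{\ii t})(x)
=\sum_\nu B_{\lambda\nu}(x)\,G(x-\ii\ep_1\nu)\,e^{-\pi t(x-\ii\ep_1\nu)^2},
\end{align}
where $B_{\lambda\nu}$ is a sum of $M_{\lambda\nu}$ products of at most
$C|\lambda|$ factors of size $1+O(|h|/\delta)$.
Cauchy's estimate on $|h|=\delta/(1+|\lambda|)$ and Lemma \ref{lem:taylor} (2)
give
\begin{align}\label{eq:term}
\bigl|\bigl(B_{\lambda\nu}(x)G(x-\ii\ep_1\nu)\bigr)^{(j)}\bigr|
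\le CM_{\lambda\nu}\Bigl(\frac{1+|\lambda|+|x|}{\delta(x)}\Bigr)^C .
\end{align}

Let $x^0\in\bbR^N$. On the ball $|x-x^0|\le c/(1+|\lambda|+|x^0|)$, the
exponential in \eqref{eq:expand} is at most $Ce^{\kappa\nu^2-\pi t(x^0)^2}$.
We sum over $\nu$ using Lemma \ref{lem:mult}.
By Proposition \ref{prp:inter}, $(\Delta D_\lambda F_{\ii t})^{(j)}$ is
holomorphic on the whole ball. The exponent of $\delta^{-1}$ in \eqref{eq:term}
is independent of $\lambda$, so Lemma \ref{lem:divide} replaces this factor by a
fixed power of $1+|\lambda|+|x^0|$.
\end{proof}

\begin{prp}\label{prp:gauss}
For each $j$ there is $C$ such that on $\bbR^N$
\[
|(\Delta F_{\ii t})^{(j)}(x)|\le C(1+|x|)^Ce^{-\pi tx^2},\qquad
|(\Delta\,UF_{\ii t})^{(j)}(p)|\le C(1+|p|)^Ce^{-\pi p^2/t}.
\]
\end{prp}

\begin{proof}
The first bound is the case $\lambda=0$ of Lemma \ref{lem:DF}.
By Lemma \ref{lem:psibound},
\[ |\Delta(p)\psi(-x,p)\mu(x)/\Delta(x)|\le Ce^{C|x|}(1+|p|)^Ce^{C|h||p|}. \]
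Cauchy's estimate on $|h|=h_0/(1+|p|)$ bounds each Taylor coefficient of this
function by $Ce^{C|x|}(1+|p|)^C$.
Since $e_\lambda(p)\ge e^{2\pi\ep_1\lambda\cdot p}$, formula \eqref{eq:inter} and
Lemma \ref{lem:DF} give
\[
|(\Delta\,UF_{\ii t})^{(j)}(p)|
\le C(1+|\lambda|+|p|)^Ce^{\kappa\lambda^2-2\pi\ep_1\lambda\cdot p}.
\]
The exponent equals $\pi t(\ep_1\lambda-p/t)^2-\pi p^2/t$.
By symmetry we may assume $p_1\ge\cdots\ge p_N$, and then we choose
$\lambda_\alpha=\lfloor p_\alpha/(t\ep_1)\rfloor$.
\end{proof}

\subsection{Step 3. Asymptotics of norms}

Fix $\lambda^0\in\bbZ^N$ with $\lambda^0_1>\cdots>\lambda^0_N$, and let
$\lambda=n\lambda^0$ with $n\to\infty$.
We write $f=\calO(r_n)$ if $|f^{(j)}|\le C_jr_n$ for every $j$.
This notation is compatible with products, and it is implied by a bound $O(r_n)$
which is uniform on $|h|\le h_0$. Put
\[ J_n\seteq(2t)^{-N/2}\,V(\ep_1\lambda)^{2\gamma}\,e^{2\kappa\lambda^2}. \]
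Since $\gamma=1$ at $h=0$, we have $e^{2\kappa\lambda^2}/J_n=\calO(1)$ and
\begin{align}\label{eq:J}
|J_n^{(j)}|\le Cn^{N(N-1)}(\log n)^je^{2\kappa\lambda^2}.
\end{align}

\begin{prp}\label{prp:norm}
Both integrals
\[
I_n\seteq\int_{\bbR^N}(D_\lambda F_{\ii t})(x)\,(D_\lambda F_{\ii t})(-x)\,\mu\,dx,
\qquad
I'_n\seteq t^{-2d}\int_{\bbR^N}e_\lambda^2\,F_{\ii/t}^2\,\mu\,dx
\]
are of the form $J_n(1+\calO(n^{-1/2}))$.
\end{prp}

\begin{proof}
We first show that, for fixed $|q|<1$,
\begin{align}\label{eq:Zone}
\hZ=1+\calO(n^{-1})\quad\text{if}\quad
|a|\le Cn,\quad |a_\ab|\ge n/C\ (\alpha\ne\beta),\quad\delta\ge e^{-\sqrt n}.
\end{align}
If $|Y|\le cn$ with $c$ small, then $|E_\ab|\ge n/(2C)$ for $\alpha\ne\beta$.
The product of the factors of $z_Y$ with $\alpha\ne\beta$ is then $1+O(n^{-1})$,
uniformly in $Y$ and $h$. The other factors form a product
$\prod_\alpha z_{Y_\alpha}$ of weights of rank one.
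By Lemma \ref{lem:taylor} (1), each Taylor coefficient of
$\sum_Yq^{|Y|}\prod_\alpha z_{Y_\alpha}$ converges absolutely.
By the same lemma, the terms with $|Y|>cn$ in this sum and in $Z$ contribute an
exponentially small amount. So \eqref{eq:Zone} follows from
Fact \ref{fct:inst} (3).

\smallskip
\emph{The integral $I_n$.}
Let $X_n\seteq\{x\in\bbR^N\mid|x|\le\sqrt n,\ \delta(x)\ge e^{-\sqrt n}\}$.
By Lemma \ref{lem:DF} and $|\mu/\Delta^2|\le Ce^{C|x|}$, the complement of $X_n$
contributes $J_n\calO(n^{-1})$.
On $X_n$, any fixed power of $\delta^{-1}$ or $e^{|x|}$ is at most
$e^{C\sqrt n}$. By \eqref{eq:term} and Lemma \ref{lem:mult}, we may therefore drop
the terms of \eqref{eq:expand} with $\nu\notin\frkS_N\lambda$, with an error
$J_n\calO(e^{-cn})$.

What remains of $D_\lambda F_{\ii t}$ is $\sum_{\sigma\in\frkS_N}f(\sigma x)$,
where $f$ is the term $\nu=\lambda$. This term arises only by choosing
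$I=\{1,\ldots,l\}$ in every factor $D_l$. By \eqref{eq:D} its coefficient is
$\bfc(a)/\bfc(a+\ep_1\lambda)$.
Using \eqref{eq:cOmega}, Fact \ref{fct:stirling} (2) and \eqref{eq:Zone}, we find
on $X_n$
\begin{align*}
f(x)&=\bfc(a)\,\Omega(a+\ep_1\lambda)\,\hZ(a+\ep_1\lambda)\,
e^{\pi t(a+\ep_1\lambda)^2}\\
&=\bfc(a)\,V(\ep_1\lambda)^\gamma\,
e^{\kappa\lambda^2-\pi tx^2+2\pi\ii t\ep_1\lambda\cdot x}\,
\bigl(1+\calO(n^{-1/2})\bigr).
\end{align*}
Now $N!\,\mu\,\bfc(\sigma a)\bfc(-\sigma'a)=\bfc(\sigma a)/\bfc(\sigma'a)$.
This ratio is a product of factors $S_b(z)S_b(g-z)/(S_b(-z)S_b(g+z))$ with
$z=a_\ab$. Hence it is holomorphic and $O(e^{C|x|})$ in a strip around $\bbR^N$,
uniformly in $h$. Therefore
\[
\frac{I_n}{J_n}=\frac{(2t)^{N/2}}{N!}\sum_{\sigma,\sigma'}\int_{\bbR^N}
\frac{\bfc(\sigma a)}{\bfc(\sigma'a)}\,
e^{-2\pi tx^2+2\pi\ii t\ep_1\lambda\cdot(\sigma x-\sigma'x)}dx+\calO(n^{-1/2}).
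\]
The terms with $\sigma=\sigma'$ add up to $1$.
The others are $O(e^{-cn})$ by a shift of contour inside the strip.

\smallskip
\emph{The integral $I'_n$.} We use the identity
\begin{align}\label{eq:bumps}
e_\lambda(x)e^{-\pi x^2/t}
=\sum_\nu M_{\lambda\nu}e^{\kappa\nu^2}e^{-\pi(x-t\ep_1\nu)^2/t}.
\end{align}
Let $W$ be a symmetric function of polynomial growth, and integrate it against
the square of \eqref{eq:bumps}. By Lemma \ref{lem:mult}, the terms with
$\nu\notin\frkS_N\lambda$ are exponentially small relative to
$e^{2\kappa\lambda^2}$. So are the cross terms, since distinct points of
$\frkS_N\lambda$ are at distance at least $n$. Thus
\begin{align}\label{eq:laplace}
\frac{e^{-2\kappa\lambda^2}}{N!}\int e_\lambda^2e^{-2\pi x^2/t}W\,dx
=\int_{|y|\le\sqrt n}W(t\ep_1\lambda+y)e^{-2\pi y^2/t}dy+O(e^{-cn}).
\end{align}
Take $W=\Omega(a)\Omega(-a)\hZ^2$ with $q=e^{-2\pi/t}$.
By Fact \ref{fct:stirling} (2) and Lemma \ref{lem:conv}, it has polynomial growth
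uniformly in $h$. By Fact \ref{fct:stirling} (2) and \eqref{eq:Zone}, it equals
$V(t\ep_1\lambda)^{2\gamma}(1+\calO(n^{-1/2}))$ in the last integral.
The claim follows from $t^{-2d}\,t^{N(N-1)\gamma}(t/2)^{N/2}=(2t)^{-N/2}$.
\end{proof}

\subsection{Step 4. Uncertainty principle}

\begin{fct}[\cite{Ha,BDJ}]\label{fct:hardy}
Suppose that a function $f$ on $\bbR^N$ satisfies
$|f(x)|\le C(1+|x|)^Ce^{-\pi x^2/t}$ and
$|\widehat f(p)|\le C(1+|p|)^Ce^{-\pi tp^2}$.
Then $f$ is a polynomial times $e^{-\pi x^2/t}$.
\end{fct}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First assume \eqref{eq:param}, and put
\[ R\seteq UF_{\ii t}-t^{-d}F_{\ii/t}. \]
By Proposition \ref{prp:inter}, $R$ decays faster than any exponential, uniformly
in $h$. Hence all the integrals below are holomorphic in $h$ and may be expanded
termwise.

Let $h$ be real for a moment. By Lemma \ref{lem:res} (3), $F_{\ii t}$ is even and
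real on $\bbR^N$. We have $\overline{\psi(x,p)}=\psi(-x,p)$.
Together with Fact \ref{fct:psi} (1), this shows that $UF_{\ii t}$ is even and
real, and that $U$ agrees with its adjoint on even functions.
Also $\overline{(D_\lambda F_{\ii t})(x)}=(D_\lambda F_{\ii t})(-x)$.
Unitarity and \eqref{eq:inter} now give
\begin{align}
UR&=F_{\ii t}-t^{-d}\,UF_{\ii/t},\label{eq:UR}\\
I_n-I'_n&=\int_{\bbR^N}e_\lambda^2\,\bigl(2t^{-d}F_{\ii/t}R+R^2\bigr)\,\mu\,dx .
\label{eq:II}
\end{align}
By holomorphy these identities hold for complex $h$ too.

Suppose that $R\ne0$, and let $j$ be minimal with $R^{(j)}\ne0$.
Lemma \ref{lem:free} gives $j\ge1$. It also shows that $(\Delta\,UR)^{(j)}$ is a
non-zero multiple of the Fourier transform of $\Delta R^{(j)}$.
We apply Proposition \ref{prp:gauss}, for $t$ and for $1/t$, to the definition of
$R$ and to \eqref{eq:UR}. We find that $\Delta R^{(j)}$ satisfies the assumptions
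of Fact \ref{fct:hardy}. Since it is antisymmetric,
\[ \Delta R^{(j)}=V\,S\,e^{-\pi x^2/t} \]
with a non-zero symmetric polynomial $S$.

Choose $\lambda^0$ in Step 3 so that the top homogeneous part of $S$ does not
vanish at $\lambda^0$. By \eqref{eq:II} and Lemma \ref{lem:free},
\[
(I_n-I'_n)^{(j)}=\frac{2t^{-N^2/2}}{N!}\int e_\lambda^2\,e^{-2\pi x^2/t}\,V^2S\,dx .
\]
By \eqref{eq:laplace} with $W=V^2S$, its absolute value is at least
$c\,n^{N(N-1)}e^{2\kappa\lambda^2}$ for large $n$.
By Proposition \ref{prp:norm} and \eqref{eq:J}, it is at most
$Cn^{N(N-1)-1/2}(\log n)^je^{2\kappa\lambda^2}$.
This contradiction shows that $R=0$.

Now let the parameters be general. By Lemma \ref{lem:conv}, $Z$ converges on
$\bbR^N$ and has polynomial growth there, locally uniformly in $(b,g,\tau)$.
By Fact \ref{fct:stirling} and Lemma \ref{lem:psibound}, the integrals
\eqref{eq:Psi} and \eqref{eq:main} converge absolutely and locally uniformly.
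So both sides of \eqref{eq:main} are holomorphic on the connected domain given by
\eqref{eq:domain} and $\im\tau>0$.
For each $b$ as in \eqref{eq:param}, the identity theorem gives \eqref{eq:main}
for all $g$ and $\tau$. These $b$ are dense in $(0,1)$, so \eqref{eq:main} holds
on the whole domain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
If $b>0$ and $\gamma$ is real, then $Z_k$ is real on $\bbR^N$ by
Lemma \ref{lem:res} (3).
Put $B(\tau,\tau')\seteq\int F_\tau F_{\tau'}\mu\,dx$.
For real $g$ we have $\overline{F_\tau}=F_{-\bar\tau}$, so the theorem and
unitarity give
\[ B(\tau,\tau')=(-\ii\tau)^{-d}(-\ii\tau')^{-d}B(-1/\tau,-1/\tau'). \]
This identity is holomorphic in $g$, and so it holds at $g=Q/2+\ii m$.
Taking $\tau'=-\bar\tau$, we see that $(\im\tau)^dB(\tau,-\bar\tau)$ is invariant
under $\tau\mapsto-1/\tau$. It is also invariant under $\tau\mapsto\tau+1$.
By \eqref{eq:cOmega} and Gaussian integration along $(1,\ldots,1)$, it is a
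constant multiple of the function in the statement.
The last assertion holds because $d$ and $\gamma$ are quadratic in $m$.
\end{proof}

\subsection{Lemmas for the proof}\label{subsec:lemmas}

\subsubsection{The residue formula}

Parts (1) and (2) of the next lemma are a form of the formula of \cite{SB}.
We include a direct proof, since the normalization matters.
It starts from the expression of $z_Y$ by gamma functions of the row lengths, as
in \cite{NO}.

\begin{lem}\label{lem:res}
Let $b>0$ with $b^2$ irrational, and put $Z_k=0$ for $k<0$.

(1) As a function of $a$, $Z_k$ has at most simple poles. They lie on the
hyperplanes $a_\ab=r\ep_1+s\ep_2$ with $r,s\ge1$.

(2) Let $r,s\ge1$ and $a'\seteq(a_1-r\ep_1,a_2+r\ep_1,a_3,\ldots,a_N)$.
On the hyperplane $a_{12}=r\ep_1+s\ep_2$ we have
$(\Phi Z_k)(a)=(\Phi Z_{k-rs})(a')$.

(3) $Z_k(-a)=Z_k(a)$. By rationality this holds for every $b$.
\end{lem}

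\begin{proof}
We may take $g$ generic. Since $z_Y$ is homogeneous of degree $0$ in
$(a,\ep_1,\ep_2,g)$, we rescale for the moment to $\ep_2=1$, $\ep_1=\theta$.

\smallskip
\emph{A lattice sum.}
Choose integers $L_\alpha>k$, and put $L\seteq\sum L_\alpha$ and
$u_\alpha\seteq a_\alpha+L_\alpha\theta$.
Let $\xi\in\bbC^L$ have coordinates indexed by $v=(\alpha,j)$,
$1\le j\le L_\alpha$, in some fixed order.
Put $y_{\alpha,j}\seteq u_\alpha-j\theta$. We encode $Y$ by the point
$\xi^Y_{\alpha,j}\seteq y_{\alpha,j}+Y_{\alpha,L_\alpha-j+1}$.
With $X\seteq\sum_ve^{\xi^Y_v}$ and $B\seteq\sum_\alpha e^{u_\alpha}$ we have
$\chi_Y=(1-q_1)X+B$. So Fact \ref{fct:inst} (1) becomes
\[
(1-q_2^{-1})T_Y=A_\emptyset-A_Y,\qquad
A_Y\seteq(1-q_1)XX^*+BX^*-q_1XB^*.
\]
The function $f(w)\seteq\Gamma(1+w)/\Gamma(1+w-g)$ satisfies
$f(w-1)/f(w)=1-g/w$. Hence $z_Y=f[A_Y]/f[A_\emptyset]$.
Using $\Gamma(1+w)\Gamma(1-w)=\pi w/\sin\pi w$, we obtain
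\begin{align}\label{eq:zH}
z_Y=(-1)^{(L-1)|Y|}H(\xi^Y)/H(y),
\end{align}
where
\[
H(\xi)\seteq H_1(\xi)\,
\frac{\prod_{v<v'}(\xi_v-\xi_{v'})}
{\prod_{v\ne v'}\Gamma(1+\theta+\xi_v-\xi_{v'})
 \prod_{v,\alpha}\Gamma(1+\theta+\xi_v-u_\alpha)} .
\]
Here $H_1$ collects the factors $\Gamma(1+u_\alpha-\xi_v)$ and all the gamma
factors involving $g$. It is symmetric in $\xi$, so $H$ is antisymmetric.
If $\xi\in y+\bbZ^L$ does not come from an $N$-tuple of partitions, then
$H(\xi)=0$, because one of the displayed gamma functions has a pole. Therefore
\begin{align}\label{eq:lattice}
(-1)^{(L-1)k}H(y)Z_k=\sum_{\xi\in y+\bbZ^L,\ \sum(\xi_v-y_v)=k}H(\xi).
\end{align}

\smallskip
\emph{Proof of (1).}
By symmetry it suffices to study $a_{12}=r\theta+s+\eta$ as $\eta\to0$, where
$r\ge0$ and $s\in\bbZ$. The coordinates $a_2,\ldots,a_N$ are generic and fixed.
Take $L_1=\ell$ and $L_2=\ell+r$, so that $u_1-u_2=s+\eta$.
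Then $H_1$ is holomorphic and non-zero near all the lattice points at $\eta=0$.

At $\eta=0$, the range of the sum \eqref{eq:lattice} is stable under the $\ell$
exchanges $\xi_{1,j}\leftrightarrow\xi_{2,j}$.
Restrict it to a sufficiently large finite stable subset $\Xi$, and define
\[
\Sigma(\eta_0,\eta_1,\ldots,\eta_\ell,\eta')\seteq\sum_{\xi\in\Xi}
H\Bigl(\xi+\sum_{j=1}^\ell\eta_j\one_{(1,j)}+\eta'\sum_{j>\ell}\one_{(2,j)}\Bigr)
\Big|_{u_1=u_2+s+\eta_0}.
\]
By antisymmetry, $\Sigma$ vanishes whenever one of $\eta_1,\ldots,\eta_\ell$
does. Thus $\Sigma=\eta_1\cdots\eta_\ell\,\Sigma_1$ with $\Sigma_1$ holomorphic.
The right side of \eqref{eq:lattice} is
\begin{align}\label{eq:Sigma}
\Sigma(\eta,\ldots,\eta,0)=\eta^\ell\,\Sigma_1(0)+O(\eta^{\ell+1}).
\end{align}
The factors of $H(y)$ which can vanish at $\eta=0$ are
\[ (s+\eta)^\ell\,\Gamma(1+s+\eta)^{-\ell}\,\Gamma(1-s-\eta)^{-\ell-\min(r,1)} . \]
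Their total order is $\ell+1$ if $r,s\ge1$, and $\ell$ otherwise. This proves (1).

\smallskip
\emph{Proof of (2).}
For $a'$ use $L_1=\ell+r$ and $L_2=\ell$, which gives the same $u_\alpha$.
Rename the indices $(1,j)$ with $j>\ell$ as $(2,j)$. The base point is then
$y'=y+(s+\eta)\sum_{j>\ell}\one_{(2,j)}$.
Formula \eqref{eq:lattice} for $Z_{k-rs}(a')$ reads
\[ (-1)^{(L-1)(k-rs)}H(y')Z_{k-rs}(a')=\Sigma(\eta,\ldots,\eta,\eta). \]
The right side agrees with \eqref{eq:Sigma} up to $O(\eta^{\ell+1})$.

Let $Y^0\seteq(\emptyset,(s^r),\emptyset,\ldots,\emptyset)$.
The points $y'$ and $\xi^{Y^0}$ differ only by $\eta$ in the coordinates $(2,j)$
with $j>\ell$. At these points, no factor of $H$ involving those coordinates
vanishes at $\eta=0$. So $H(y')=H(\xi^{Y^0})(1+O(\eta))$.
By (1), $Z_{k-rs}(a')$ is regular at $\eta=0$, and by the count above $H(y')$ has
order $\ell$. Dividing by $H(y)$ and using \eqref{eq:zH}, we get
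\begin{align}\label{eq:resrect}
Z_k(a)=z_{Y^0}(a)\,Z_{k-rs}(a')+O(1).
\end{align}

Return to the scale $\ep_1\ep_2=1$, and put
$\phi(w)\seteq\Gamma_b(g^*+w)/\Gamma_b(Q+w)$.
By \eqref{eq:shift} we have $\phi[P^*e^w]=w/(w-g)$.
So Fact \ref{fct:inst} (1) gives
\[
\phi(0)^N\Phi(a)\,z_{Y^0}(a)=\phi[\chi_{Y^0}\chi_{Y^0}^*],\qquad
\chi_{Y^0}=e^{a_1}+e^{a_2}(q_1^r+q_2^s-q_1^rq_2^s)+\sum_{\alpha\ge3}e^{a_\alpha}.
\]
At $\eta=0$, the differences of the first four weights of $\chi_{Y^0}$ are $0$,
$\pm r\ep_1$, $\pm s\ep_2$ and $\pm(r\ep_1-s\ep_2)$.
The function $\phi$ is regular and non-zero at these points, so we may set
$\eta=0$ in every factor. Then $\chi_{Y^0}$ becomes $\sum_\alpha e^{a'_\alpha}$.
Thus $\Phi(a)z_{Y^0}(a)\to\Phi(a')$, while $\Phi(a)\to0$.
Multiplying \eqref{eq:resrect} by $\Phi(a)$ proves (2).

\smallskip
\emph{Proof of (3).}
The function $\Phi$ is even. The map $a\mapsto-(a_2,a_1,a_3,\ldots,a_N)$
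preserves the hyperplane in (2) and commutes with $a\mapsto a'$.
Hence the functions $Z_k(-a)$ also satisfy (1) and (2).
By induction on $k$, the difference $Z_k(a)-Z_k(-a)$ has no poles, so it is a
polynomial. It is bounded at infinity on generic lines through $0$, so it is
constant. Being odd, it is zero.
\end{proof}

\subsubsection{A lemma on convergence}

Convergence of $Z$ for generic parameters was studied in \cite{ABT,LF}.
We need a bound which is uniform in $a$ and includes real $b$, where the
individual $z_Y$ have small denominators.

\begin{lem}\label{lem:conv}
Let $(b,g)$ range over a compact subset of $\{\re b>0\}\times\bbC$, and let
$\re a$ be bounded. For $r_0$ large put
$\Pi\seteq\prod_{\alpha\ne\beta}\prod_{r,s=1}^{r_0}(a_\ab-r\ep_1-s\ep_2)$.
Then all the $\Pi Z_k$ are holomorphic, and for $k\ge1$
\[ |\Pi Z_k|\le C(1+|a|)^C\exp\bigl(Ck^{11/12}\log2k\bigr). \]
On $x\in\bbR^N$ the same bound holds for $Z_k$, since $|\Pi|\ge c$ there.
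\end{lem}

\begin{proof}
Treat $\ep_1,\ep_2$ as independent variables.
Replace $\ep_1$ by $\ep_1+c\zeta_1$ with $c$ small, and $a$ by
$a+\zeta_2(1,2,\ldots,N)$. Let $(\zeta_1,\zeta_2)$ be uniformly distributed in the
unit bidisc. By Lemma \ref{lem:res} (1), homogeneity and Fact \ref{fct:inst} (2),
the only poles of $Z_k$ with $\re\ep_1,\re\ep_2>0$ are simple poles along
$a_\ab=r\ep_1+s\ep_2$, $r,s\ge1$.
So for large $r_0$, independent of $k$, the function $\Pi Z_k$ is holomorphic on
the bidisc. The value of $\log|\Pi Z_k|$ at the center is at most its mean.
There are at most $e^{C\sqrt k}$ tuples with $|Y|=k$, so it suffices to bound the
mean of $\max_Y\log|z_Y|$.

The weights of all these $T_Y$ belong to a set $\Lambda$ of $O(k^2)$ non-zero forms
$a_\ab+r\ep_1+s\ep_2$, where $\alpha=\beta$ is allowed.
Each $w\in\Lambda$ satisfies $\mathrm{Prob}(|w|\le\eta)\le C\eta$.
Hence $M\seteq\max_{w\in\Lambda}\log(1+|g/w|)$ has $L^2$-norm at most $C\log2k$.

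A given form occurs at most $C\sqrt k$ times in $T_Y$.
Indeed, once $Y_{\alpha,i}-j$ and $Y^\vee_{\beta,j}-i$ are fixed, the box $(i,j)$
is determined by the value $Y_{\alpha,i}$, and $Y_\alpha$ has at most $\sqrt{2k}$
distinct parts. Put $\vartheta\seteq|\im(\ep_1/\ep_2)|$ and
$\varrho\seteq k^{1/12}$. At most $C\varrho^2/\vartheta$ forms satisfy
$|w|\le\varrho$. Using $\min(A,B)\le A^{3/4}B^{1/4}$, we get
\[
\log|z_Y|\le\frac{Ck}{\varrho}
+CM\min\Bigl(k,\frac{\sqrt k\,\varrho^2}{\vartheta}\Bigr)
\le Ck^{11/12}\bigl(1+M\vartheta^{-1/4}\bigr).
\]
The mean of $\vartheta^{-1/2}$ is bounded, and the Cauchy--Schwarz inequality
finishes the proof.
\end{proof}

\subsubsection{A lemma on Taylor coefficients}

\begin{lem}\label{lem:taylor}
Assume \eqref{eq:param}. For each $j$ there is $C$ such that the following hold
for all $x\in\bbC^N$ with $\delta(x)>0$.

(1) $|z_Y^{(j)}|\le C\bigl((1+|x|+|Y|)/\delta\bigr)^C$ for all $Y$.
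This is also true for $N=1$, with $x=0$ and $\delta=1$.

(2) $|(\Delta\Phi\hZ)^{(j)}|\le C\bigl((1+|x|)/\delta\bigr)^C$.
\end{lem}

\begin{proof}
(1) For a character put $\Eu(\sum n_we^w)\seteq\prod_{w\ne0}w^{n_w}$.
The multiplicity $m$ of the weight $\ep_1$ in $T_Y$ is the total number of
removable corners of $Y$. We have
\[
z_Y=(-h)^m\,\Theta\prod_{w\ne\ep_1}\Bigl(1-\frac h{w-\ep_1}\Bigr),\qquad
\Theta\seteq\frac{\Eu(q_1^{-1}T_Y)}{\Eu(T_Y)} .
\]
Thus $z_Y^{(j)}=0$ unless $m\le j$.
Since $T_Y^*=(q_1q_2)^{-1}T_Y$ and $\Eu(\chi^*)=\pm\Eu(\chi)$,
Fact \ref{fct:inst} (1) gives
\[
\Theta^2=\pm\Eu(-P^*T_Y)=\pm\Eu(\chi_Y\chi_Y^*-\chi_\emptyset\chi_\emptyset^*).
\]
The character $\chi_Y$ has only $2m+N$ terms, one for each addable or removable
corner. So the number of factors of $\Theta^2$ is bounded in terms of $j$.

Every non-zero weight of $\chi_Y\chi_Y^*$, $\chi_\emptyset\chi_\emptyset^*$ or
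$q_1^{-1}T_Y$ has absolute value between $c\,\delta/(1+|Y|)$ and $C(1+|x|+|Y|)$.
For the lower bound, use $|\im a_\ab|\ge\delta$ if the weight involves $a$.
Otherwise use Liouville's inequality $|r\ep_1+s\ep_2|\ge c/(|r|+|s|)$.
This bounds $\Theta$. It also bounds the first $j$ Taylor coefficients of the last
product, which has at most $2N|Y|$ factors.

(2) By Lemma \ref{lem:conv} we may expand $Z$ termwise in $h$.
Summing (1) against $q^{|Y|}$ gives the bound for $\hZ$. Next,
\[
\Delta\Phi=V\prod_{\alpha\ne\beta}
\frac{\Gamma_b(\ep_2-h+a_\ab)}{\Gamma_b(\ep_2+a_\ab)}.
\]
By the Weierstrass product, $\Gamma_b'(z)/\Gamma_b(z)$ is a linear function minus
$z^{-1}+\sum_wz^2/(w^2(z+w))$. Here $w=r\ep_1+s\ep_2$ runs over
$(r,s)\in\bbZ_{\ge0}^2\setminus\{0\}$.
Splitting the sum at $w=2|z|$, we bound it by $C(1+|z|)^4/\min(1,|\im z|)$.
So the above ratios are bounded for $|h|\le c\,\delta/(1+|x|)^4$, and Cauchy's
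estimate applies.
\end{proof}

\subsubsection{Two elementary lemmas}

\begin{lem}\label{lem:divide}
Let $f$ be holomorphic near the ball $|x-x^0|\le\varrho$ in $\bbC^N$, with
$\varrho\le1$. Suppose that on this ball
\[
|f(x)|\le B\prod_{i=1}^M\min\bigl(1,|\re x_{\alpha_i\beta_i}-c_i|\bigr)^{-1},
\qquad\alpha_i\ne\beta_i,\ c_i\in\bbR.
\]
Then $|f(x^0)|\le B(C/\varrho)^M$, where $C$ depends only on $N$.
\end{lem}

\begin{proof}
Fix a real unit vector $v$ with distinct entries.
The function $\log|f(x^0+\varrho\zeta v)|$ is subharmonic on $|\zeta|\le1$.
The mean over this disc of $-\log\min(1,|\varrho\,v_\ab\re\zeta-u|)$ is at most
$\log(C/\varrho)$, uniformly in $u\in\bbR$.
\end{proof}

\begin{lem}\label{lem:mult}
Let $\kappa>0$. Then $\sum_\nu M_{\lambda\nu}e^{\kappa\nu^2}\le Ce^{\kappa\lambda^2}$
for all dominant $\lambda$. If $\lambda=n\lambda^0$ as in Step 3, then the sum
over $\nu\notin\frkS_N\lambda$ is at most $Ce^{\kappa\lambda^2-cn}$.
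\end{lem}

\begin{proof}
If $\nu$ is dominant and $M_{\lambda\nu}\ne0$, then $\lambda-\nu$ is a sum of
positive roots. Hence $\lambda^2-\nu^2\ge\lambda\cdot(\lambda-\nu)$.
By the symmetry of $M_{\lambda\nu}$ in $\nu$,
\[
\frac1{N!}\sum_{\nu\notin\frkS_N\lambda}M_{\lambda\nu}e^{\kappa(\nu^2-\lambda^2)}
\le\sum_{\nu\ne\lambda}M_{\lambda\nu}e^{\kappa\lambda\cdot(\nu-\lambda)}
\le\prod_{l<N}\bigl(1+2^Ne^{-\kappa m_l}\bigr)^{m_l}-1 .
\]
The second inequality comes from evaluating $e_\lambda$ at
$2\pi\ep_1p=\kappa\lambda$. The right side is bounded, and it is $O(e^{-cn})$ if
$m_l\ge n$ for all $l<N$.
\end{proof}

\section{Conclusion and Remarks}\label{sec:rmk}

We have proved that the partition function with adjoint matter transforms under
$\tau\mapsto-1/\tau$ by the Ruijsenaars kernel, in every rank.
The coupling $\tau$ is invisible in the residue condition \eqref{eq:exchange}.
It enters only through the decay of $F_\tau$ in real directions and its growth in
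imaginary directions. The spectral transform exchanges these two rates, and this
is the source of the duality.

Corollary \ref{cor:sphere} includes the round sphere $b=1$, where individual terms
of \eqref{eq:Z} are singular but their sums $Z_k$ are not.
In that case the derivatives of $\log\calZ$ at $m=0$ compute integrated
correlators of $\calN=4$ Yang--Mills theory.
The corollary gives the modular invariance of the fourth and all higher
derivatives at every finite $N$.
Our statements concern the integral \eqref{eq:sphere} itself. We do not construct
the four-dimensional path integral, or identify \eqref{eq:sphere} with a
correlation function of probabilistic Toda theory.

For a general gauge group, S-duality should exchange the group with its Langlands
dual. Steps 2--4 use little beyond the geometry of the Weyl group.
To extend them one needs analogues of Fact \ref{fct:psi} and of
Lemmas \ref{lem:res}--\ref{lem:taylor}, and our proofs of these lemmas depend on
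Young diagrams. The theory with $2N$ fundamental hypermultiplets is another
natural case. Its residue formula is known \cite{SB}, but its asymptotics at large
$a$ is more complicated than \eqref{eq:Zone} when $N\ge3$.
Neither case is treated here.

\end{document}
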